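\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{cite}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[top=0.8in, bottom=0.9in, left=0.9in, right=0.9in]{geometry}

\def\calB{\mathcal{B}}
\def\calZ{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\bd}{\mathbf{d}}
\newtheorem{observation}{Observation}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\noindent {\textbf{Proof:}}\rm}{\hfill $\Box$ \rm\bigskip}

\title{Near-Linear Decision Trees for Batched Unit-Disk Range Searching\\ and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\vspace{-0.6in}

\begin{abstract}
Given $n$ points and $n$ unit disks in the plane, we ask how many sign tests on the input are needed to decide, for every point and every disk, whether the point lies inside, on, or outside the disk. The known algorithms for this problem, and for its analogue for lines (Hopcroft's problem), make $O(n^{4/3})$ tests. We prove that, for any fixed $\eps>0$, both problems have algebraic decision trees of depth $O(n^{1+\eps})$ in which every test polynomial depends on only $n^{o(1)}$ input coordinates. The inputs are arbitrary real numbers. The trees are nonuniform, and some of their test polynomials have high degree. A near-linear depth was previously known only with tests that depend on the entire input. Our bound holds for the following classical problems, for all of which the known algorithms have exponent $4/3$.
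\begin{enumerate}
\item Batched range counting for unit disks or halfplanes, and counting the incidences between points and unit circles or lines. For range counting the exponent $1$ is optimal.
\item Counting the intersecting pairs among $n$ congruent circles or $n$ line segments.
\item Distance selection.
\item The discrete $2$-center problem.
\end{enumerate}
The proof rests on a rigidity phenomenon. An expanding graph of near-incidences is held in place by $n^{o(1)}$ of its points and curves, no matter how many different scales occur in the input.
\end{abstract}

\section{Introduction}
\label{sec:intro}

We study offline range searching with unit disks and with halfplanes. Given $n$ points and $n$ unit circles (or $n$ lines) in the plane, the task is to find the position of each point relative to each curve. The answer determines all range counts and all incidences.

After a long series of improvements (see~\cite{ref:Matousek93,ref:KatzSharir}), Chan and Zheng~\cite{ref:ChanZheng} solved the counting problem for lines in $O(n^{4/3})$ time, and Wang~\cite{ref:WangUnit} obtained the same bound for unit disks. The exponent $4/3$ is widely conjectured to be optimal. There can be $\Theta(n^{4/3})$ point-line incidences~\cite{ref:ST}, and Erickson~\cite{ref:Erickson} proved an $\Omega(n^{4/3})$ lower bound for partitioning algorithms. It is natural to ask whether this barrier already shows up in the number of questions that an algorithm must ask about its input.

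This number is measured by {\em algebraic decision trees}. Each internal node of such a tree branches on the sign of a real polynomial in the input coordinates, each leaf holds an answer, and the cost is the depth. The {\em arity} of the tree is the largest number of variables in one of its polynomials. We call a test {\em simple} if it has constant degree and a constant number of variables.

For linear problems, decision trees are far more efficient than the known algorithms. Kane, Lovett, and Moran~\cite{ref:KLM} solved 3SUM with $O(n\log^2 n)$ linear tests of arity six. For several nonlinear relatives of 3SUM, subquadratic trees are known, but they are not near-linear~\cite{ref:Barba,ref:Aronov}. For our problems two bounds are known. The algorithms of~\cite{ref:ChanZheng,ref:WangUnit} make $O(n^{4/3})$ simple tests. At the other extreme, a theorem of Grigoriev~\cite{ref:Grigoriev} gives depth $O(n\log n)$ with tests of high degree that involve all input coordinates. Applying the latter to the subproblems of size $s$ produced by cuttings gives depth roughly $n^{4/3}/s^{1/3}$ for arity $s$, which is $n^{4/3-o(1)}$ when $s=n^{o(1)}$. We know of no better published bound.

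In this paper we lower the exponent from $4/3$ to $1+\eps$, where $\eps>0$ is an arbitrarily small constant. Call a family of trees {\em local} if its arity is $2^{O(\sqrt{\log n\log\log n})}$, where the implied constant may depend on $\eps$. Our main result (Theorem~\ref{theo:main}) is a local tree of depth $O(n^{1+\eps})$ that determines all $n^2$ point-curve positions. It needs no general position assumption, and no bound on the precision or the spread of the input.

The result has two limitations. It bounds only the number of tests, so it does not give a faster real-RAM algorithm. Also, although most steps of the construction use simple tests, two steps use polynomials whose degree can be exponential. Whether trees of constant degree can have near-linear depth remains open.

\paragraph{Batched range counting and Hopcroft's problem.}
We obtain local trees of depth $O(n^{1+\eps})$ for counting the points in each of $n$ unit disks or halfplanes, and for identifying all incidences. Range counting has at least $n!$ possible outputs, so every decision tree for it has depth $\Omega(n\log n)$. Hence our exponent is optimal up to $\eps$.

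\paragraph{Counting intersections.}
The intersecting pairs among $n$ congruent circles~\cite{ref:WangUnit}, or among $n$ segments~\cite{ref:ChanZheng}, can be counted in $O(n^{4/3})$ time. Our trees find the entire intersection graph with $O(n^{1+\eps})$ tests.

\paragraph{Distance selection.}
The $j$-th smallest distance among $n$ points can be found in $O(n^{4/3})$ time, by a randomized algorithm of Chan and Zheng~\cite{ref:ChanZheng} or by a recent deterministic algorithm of Wang~\cite{ref:WangSelect}. We give a deterministic local tree of depth $O(n^{1+\eps})$.

\paragraph{Discrete $2$-center.}
Agarwal, Sharir, and Welzl~\cite{ref:ASW} solved this problem in $O(n^{4/3}\log^5n)$ time, and the logarithmic factor was reduced in~\cite{ref:WangUnit}. We again obtain depth $O(n^{1+\eps})$. The same holds for finding the threshold of any monotone property of the unit-disk graph.

\paragraph{Related techniques.}
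The scheme of sorting a sample and inferring other signs is from~\cite{ref:KLM}. The inference there uses linear dependencies among the tested forms. Our polynomials are linearly independent, and we use rigidity instead. Dvir, Garg, Oliveira, and Solymosi~\cite{ref:DGOS} bounded the degrees of freedom of configurations with many exact collinearities by a scaling method. We need a statement for sparse graphs of approximate incidences. Its proof uses a fixed point in the spirit of Lewis weights~\cite{ref:CohenPeng}, the passage from local to global correlation of Barak, Raghavendra, and Steurer~\cite{ref:BRS}, and the trace argument of Arora, Barak, and Steurer~\cite{ref:ABS}. The reduction of disks to pairs of grid cells follows~\cite{ref:WangUnit}.

\medskip
Section~\ref{sec:tree} constructs the decision trees, and Section~\ref{sec:app} derives the applications. Section~\ref{sec:con} lists some open questions. One spectral lemma is proved in the appendix.

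\section{The decision trees}
\label{sec:tree}

Throughout this section $0<\eps\leq 1/2$ is fixed, $\gamma=\eps/(1+\eps)$, and $n$ is larger than a suitable constant. Implied constants, and the exponents hidden in $\polylog n$, may depend on $\eps$. A predicate of constant semialgebraic complexity on $O(1)$ input objects costs $O(1)$ simple tests, and we use this without further comment.

\paragraph{An overview.}
The tree works in rounds and maintains the set $E$ of point-curve pairs whose position is still unknown. A round takes a sample of about $n^{1+2\eps}$ pairs of $E$ and extracts from it a graph $H$ in which small vertex sets span few edges. It then sorts the edges of $H$ by the vertical distance between the point and the curve. We think of the edges with small distances as incidences.

We show that these incidences make $H$ almost rigid. Once $n^{o(1)}$ vertices, called {\em seeds}, are held fixed, many other vertices can move only by an amount that is small compared with the larger distances. Therefore many positions are functions of the seeds and of the outcomes of the simple tests. These functions are complicated, but they have few variables, and Grigoriev's theorem evaluates all of them with few tests. Since $H$ comes from a random sample, a proportional share of $E$ is resolved.

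The rigidity argument linearizes the incidence equations, and so it needs approximate values of their coefficients. Finitely many tests cannot approximate numbers that occur at arbitrarily many different scales. The Scale Lemma shows that in such a case many edges are already resolved by sorting.

Sections~\ref{sec:reduction} and~\ref{sec:basic} set up the problem. Section~\ref{sec:graph} chooses $H$, and Section~\ref{sec:tests} lists the tests of a round. The Scale Lemma and the Pinning Lemma are proved in Sections~\ref{sec:scale} and~\ref{sec:pin}. Section~\ref{sec:infer} shows that a round makes progress, and Section~\ref{sec:summary} adds up the costs.

\subsection{Reducing the problem to a sign problem}
\label{sec:reduction}

Let $I_x$ and $I_a$ be closed intervals of length at most $1$. Let $f(x,a)$ be a fixed semialgebraic function that is smooth near $I_x\times I_a$ and satisfies, on this rectangle and for a constant $C_0$,
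\begin{equation}\label{equ:f}
1\leq f_{xa}\leq C_0,\qquad |f_{xxa}|\leq C_0,\qquad |f_{xaa}|\leq C_0.
\end{equation}
A {\em point} $u$ is a pair $(x_u,y_u)\in I_x\times\mathbb{R}$. A {\em curve} $v$ is a pair $(a_v,b_v)\in I_a\times\mathbb{R}$, which represents the graph of $x\mapsto b_v+f(x,a_v)$. We call $a_v$ its {\em slope}. Points and curves are {\em objects}. The {\em residual} of a pair $g=(u,v)$ is
$$R_g=R(u,v)=y_u-b_v-f(x_u,a_v).$$
In the {\em sign problem} we are given $n$ objects and must find the signs of all residuals.

\begin{theorem}\label{theo:sign}
The sign problem has a local algebraic decision tree of depth $O(n^{1+2\eps}\polylog n)$.
\end{theorem}

We prove Theorem~\ref{theo:sign} in the rest of this section. The next lemma explains why it suffices.

\begin{lemma}\label{lem:reduce}
Consider $n$ points together with either $n$ lines or $n$ disks of a common radius $r$, where $r^2$ is a constant or a polynomial of constant degree in $O(1)$ input coordinates. With $O(n\log n)$ simple tests, finding all point-curve positions reduces to sign problems of total size $O(n)$. A test of arity $s$ in one of these problems can be simulated by $O(1)$ tests of arity $O(s)$ on the input.
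\end{lemma}
\begin{proof}
Vertical lines are handled by sorting. For the lines $y=ax+b$, let $x_0$ be the smallest $x$-coordinate of a point and $a_0$ the smallest slope. Let $X$ and $A$ be the ranges of these two quantities, where a zero range is replaced by $1$. Then
$$\frac{y-ax-b}{XA}=\frac{y-a_0x}{XA}-\frac{b+(a-a_0)x_0}{XA}-\frac{x-x_0}{X}\cdot\frac{a-a_0}{A}.$$
This is a residual for $f(x,a)=xa$ on $[0,1]^2$. Tests are translated by clearing denominators.

Now consider disks. The case $r=0$ is solved by sorting, so let $r>0$. Sort the $x$-coordinates of all points and centers, and cut the list into runs wherever two consecutive values differ by more than $r$. Starting at the first value of each run, lay down intervals of length $r/10$, and locate each value of the run among them by binary search. Do the same for the $y$-coordinates. Every point and every center now lies in a known square cell. A point and a center in different runs are more than $r$ apart.

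Take a cell of points and a cell of centers in the same runs, whose indices differ by $(i,j)$. If $|i|,|j|\leq 1$, all their distances are less than $r$. If $\max(|i|,|j|)\geq 12$ or $\min(|i|,|j|)\geq 9$, all their distances exceed $r$. Otherwise, after exchanging or reflecting the axes, $|i|\leq 8$ and $j\geq 2$. Scale by $1/r$. Let $x,a\in[0,1/10]$ be the horizontal offsets of a point and a center within their cells, and let $y,b$ be their $y$-coordinates. The position of the point is given by the sign of $y-b-f(x,a)$, where
$$f(x,a)=\sqrt{1-t^2},\qquad t=i/10+x-a\in[-0.9,0.9].$$
Since $f_{xa}=(1-t^2)^{-3/2}$, condition~\eqref{equ:f} holds with $C_0=200$. Each cell takes part in $O(1)$ such problems. After multiplication by a power of $r$, a polynomial in the new coordinates of $s$ objects has the form $A+Br$, where $A$ and $B$ are polynomials in $O(s)$ input coordinates. Its sign follows from the signs of $A$, $B$, and $A^2-B^2r^2$.
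\end{proof}

\subsection{Basic concepts and observations}
\label{sec:basic}

Define
$$G(x,x_0;a,a_0)=f(x,a)-f(x,a_0)-f(x_0,a)+f(x_0,a_0)=\int_{x_0}^{x}\!\int_{a_0}^{a}f_{xa}.$$
The first two parts of the following observation are immediate from~\eqref{equ:f}, and the third is a direct substitution.

\begin{observation}\label{obser:G}
\begin{enumerate}
\item $G(x,x_0;a,a_0)=G(x,x_0;a,c)+G(x,x_0;c,a_0)$. Also, $G(x,x_0;a,a_0)$ equals $(x-x_0)(a-a_0)$ times a number in $[1,C_0]$.
\item For any two points $(x,y)$ and $(x',y')$, the function $a\mapsto (y'-f(x',a))-(y-f(x,a))$ is monotone.
\item Turn each curve $(a,b)$ into the point $(-a,b)$, turn each point $(x,y)$ into the curve $(x,y)$, and replace $f$ by $\tilde f(X,A)=-f(A,-X)$. Then~\eqref{equ:f} is preserved and all residuals are negated.
\end{enumerate}
\end{observation}

By the third part, points and curves play symmetric roles. We will often give a definition or a proof for only one of them.

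\paragraph{Tests on few variables.}
We use three known results.
\begin{enumerate}[(a)]
\item Any $s$ polynomials of degree at most $d$ in $\ell$ real variables realize $(sd)^{O(\ell)}$ sign vectors~\cite{ref:PollackRoy}.
\item Consider a formula with $\ell$ free variables and one block of $k$ quantified variables, whose atoms are sign conditions on $s$ polynomials of degree at most $d$. It is equivalent to a Boolean combination of sign conditions on $(sd)^{O(k\ell)}$ polynomials of degree $d^{O(k)}$ in the free variables~\cite[Chapter~14]{ref:BPR}.
\item If a finite set of polynomials realizes $W$ sign vectors, then an algebraic decision tree of depth $O(\log W)$ in the same variables finds the sign vector of any given input~\cite{ref:Grigoriev}.
\end{enumerate}
Applying (b), (a), and (c) in this order gives the next lemma.

\begin{lemma}\label{lem:seedtests}
Consider $t$ formulas in the same $\ell$ free variables. Suppose that each has one block of $O(k)$ quantified variables, and that its atoms are sign conditions on $n^{O(1)}$ polynomials of constant degree. Then all $t$ truth values can be found by $O(k\ell^2\log n+\ell\log t)$ tests on the free variables.
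\end{lemma}

\paragraph{Ranges.}
Choose a list of at most $k$ objects, with repetitions allowed, and give each entry a label consisting of $O(1)$ real numbers. Choose also a semialgebraic condition on two labels. The pairs formed by a point entry and a curve entry whose labels satisfy the condition make up a set of point-curve pairs, which we call a {\em $k$-range}. The condition must come from a fixed finite collection, namely the conditions used in Section~\ref{sec:infer}. The labels are arbitrary, so the family of $k$-ranges does not depend on the input. By (a), it has $n^{O(k)}$ members for $k\leq 3n$.

\begin{lemma}\label{lem:sample}
Let $E$ be a set of at least $n^{1+2\eps}$ pairs, and let $p=n^{1+2\eps}/|E|$. There is a subset $E'\subseteq E$ with $|E'|\geq n^{1+2\eps}/2$ such that, for all $k\leq 3n$ and all $k$-ranges $T$,
$$|T\cap E'|\leq 6p\,|T\cap E|+O(k\log n).$$
\end{lemma}
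\begin{proof}
Keep each pair of $E$ independently with probability $p$. By the Chernoff bound, $|T\cap E'|\geq t$ has probability at most $2^{-t}$ whenever $t\geq 6p|T\cap E|$. Take a union bound over all $k$ and all $k$-ranges. The bound on $|E'|$ also holds with high probability.
\end{proof}

\paragraph{Parameters.}
Let $C$ be a sufficiently large constant. In the order listed, let $M_1,M_1',K,M_2,M_2'$ be the smallest powers of two such that
\begin{equation}\label{equ:par}
\begin{gathered}
M_1^{\gamma}\geq C\log n,\qquad (M_1')^{\gamma}\geq CM_1^2\log n,\qquad K^{\gamma}\geq CM_1',\\
M_2^{\gamma}\geq C\log n/\kappa,\qquad (M_2')^{\gamma}\geq CM_2^2\log n/\kappa,\qquad\text{where } \kappa=1/(100K).
\end{gathered}
\end{equation}
These five numbers are increasing and are all $\polylog n$. We also put $\rho=n^{-3}$ and $m=2^{\lceil C'\sqrt{\log n\log\log n}\,\rceil}$, where $C'$ is a sufficiently large constant.

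\subsection{Choosing a dense subgraph}
\label{sec:graph}

Let $E$ be the set of unresolved pairs at the start of a round, and assume that $|E|\geq n^{1+2\eps}$. Let $E'$ be given by Lemma~\ref{lem:sample}, and view it as a bipartite graph on the objects. Choose a vertex set $V_0$ that maximizes the ratio $N/|V_0|^{1+\eps}$, where $N$ is the number of edges spanned by $V_0$. The maximum ratio is at least $n^{\eps}/2$.

Put $\Delta=\lceil N/|V_0|\rceil$. In the subgraph induced by $V_0$, replace each vertex of degree $d$ by $\lceil d/\Delta\rceil$ copies, and share its edges among the copies so that each gets at most $\Delta$. Let $H$ be the resulting graph, and let $k$ be its number of vertices. Then $|V_0|\leq k\leq 3|V_0|$. By the choice of $V_0$, the following hold.
\begin{itemize}
\item[(H1)] $H$ has $N$ edges and maximum degree at most $\Delta$, and $2N\leq k\Delta\leq 6N$. Both $N/k$ and $k$ are $\Omega(n^{\eps})$.
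\item[(H2)] Every set $S$ of vertices spans at most $9N(|S|/k)^{1+\eps}$ edges.
\end{itemize}
The graph $H$ depends only on $E$, so choosing it costs no tests. We treat its vertices as separate objects. Its edges are distinct pairs of $E'$. We need two consequences of (H1) and (H2).

\begin{lemma}\label{lem:spread}
Suppose that some edges of $H$ are divided into classes of at most $6N/M$ edges each, and that every vertex selects at most $L$ classes. Then at most $9LM^{-\gamma}N$ edges belong to a class that is selected by both of their endpoints.
\end{lemma}
\begin{proof}
Suppose that a class contains $e$ such edges and is selected by the vertex set $S$. By (H2), $(e/9N)^{1-\gamma}\leq |S|/k$. Also, $e/9N\leq 1/M$. Hence $e\leq 9NM^{-\gamma}|S|/k$. The sizes $|S|$ add up to at most $Lk$ over all classes.
\end{proof}

\begin{lemma}\label{lem:corr}
Assign to each vertex $w$ of $H$ the orthogonal projection $\Pi_w$ onto a two-dimensional subspace of a Euclidean space. If $\sum_w\Pi_w\preceq (k/m)I$, then at most $\kappa N$ edges $(u,v)$ satisfy $\tr(\Pi_u\Pi_v)>1/4$.
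\end{lemma}

The proof of Lemma~\ref{lem:corr} is in the appendix.

\paragraph{Quantiles and gaps.}
Sort the slopes of the $k'$ curves of $H$. For a power of two $M$, the {\em $M$-quantiles} are the slopes at the positions $\max(1,\lceil ik'/M\rceil)$, $0\leq i\leq M$. An {\em $M$-gap} is an open interval between two consecutive distinct $M$-quantiles. We make the same definitions for the $x$-coordinates of the points of $H$. We will use only the following properties. There are at most $M+1$ quantiles of order $M$, and they include the two extreme values. They are also quantiles of every larger order. Finally, an $M$-gap contains at most $k/M$ vertices, and so these vertices have at most $6N/M$ edges.

\subsection{The tests of a round}
\label{sec:tests}

A round has five steps. The first three use only simple tests. Whenever we sort, we also record all ties.

\paragraph{Step 1.}
Sort the $x$-coordinates and the slopes. The vertices that define the $M_2'$-quantiles become seeds. If $a_v$ lies in an $M_2'$-gap, let $\theta_v$ be the length of this gap. Cut the gap into $1/\rho$ equal parts, find the part containing $a_v$ by binary search, and let $\hat a_v$ be its midpoint. If $a_v$ is an $M_2'$-quantile, put $\theta_v=0$ and $\hat a_v=a_v$. Define $\lambda_u$ and $\hat x_u$ for each point $u$ in the same way. All these numbers are known linear functions of the quantiles, and
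\begin{equation}\label{equ:box}
|x_u-\hat x_u|\leq\rho\lambda_u,\qquad |a_v-\hat a_v|\leq\rho\theta_v.
\end{equation}

\paragraph{Step 2.}
For each $M_2'$-quantile $x_0$ of the $x$-coordinates and each $M_2'$-quantile $a_0$ of the slopes, sort together the numbers
\begin{equation}\label{equ:YB}
Y_u=y_u-f(x_u,a_0)\qquad\text{and}\qquad B_v(x_0)=b_v+f(x_0,a_v)-f(x_0,a_0),
\end{equation}
over all points $u$ and curves $v$ of $H$. Note that
$$Y_u-B_v(x_0)=R(u,v)+G(x_u,x_0;a_v,a_0).$$
The sign of $G(x_u,x_0;a_v,a_0)$ is known from Step~1. We say that $(x_0,a_0)$ {\em settles} the pair $(u,v)$ if
\begin{equation}\label{equ:settle}
\big(Y_u-B_v(x_0)\big)\cdot G(x_u,x_0;a_v,a_0)\leq 0.
\end{equation}
In that case the signs of the two factors determine the sign of $R(u,v)$. An edge is {\em settled} if some choice of $(x_0,a_0)$ settles it. If an edge $(u,v)$ is not settled, then neither $x_u$ nor $a_v$ is a quantile.

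\paragraph{Step 3.}
Find the sign of $R_g$ for each edge $g$ of $H$, and sort the edges by $|R_g|$. Cut the sorted list into $K$ consecutive {\em layers}, numbered $1,\ldots,K$, of at most $\lceil N/K\rceil$ edges each. Let $F_j$ be the union of the first $j$ layers, and let $\eta_j$ be the value of $|R_g|$ at the last edge of layer $j$. The endpoints of this edge become seeds. For each $j$ with $\eta_j>0$ and each $g\in F_j$, find $\lfloor R_g/(\rho\eta_j)\rfloor$ by binary search.

\paragraph{Step 4.}
A {\em configuration} assigns coordinates to all vertices of $H$. Let $\calB$ be the set of configurations that satisfy~\eqref{equ:box}. Given two configurations $z$ and $z'$, we mark the quantities of $z'$ with primes, and we define
\begin{align*}
\varphi_u(a)&=\big(y'_u-f(x'_u,a)\big)-\big(y_u-f(x_u,a)\big),\\
\psi_v(x)&=\big(b'_v+f(x,a'_v)\big)-\big(b_v+f(x,a_v)\big).
\end{align*}
Thus $\varphi_u(a)$ is the displacement of the point $u$ across the curves of slope $a$, and $\psi_v(x)$ is the displacement of the curve $v$ above $x$. Let $F$ be a set of edges. A vertex set $S$ {\em pins} an edge $(u,v)$ {\em with respect to $F$} if, for all $z,z'\in\calB$ that agree on $S$,
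\begin{equation}\label{equ:pin}
\max\big(|\varphi_u(a_v)|,\,|\psi_v(x_u)|\big)\leq 120\,n\cdot\max_{g\in F}|R'_g-R_g|.
\end{equation}
This is a universal formula whose only free variables are the quantiles. Using Lemma~\ref{lem:seedtests}, evaluate it for all $F=F_j$, all edges, and all sets $S$ of at most $8m^2$ vertices. For each $j$, let $S_j$ be such a set that pins the largest number of edges of $F_j$ with respect to $F_j$. The vertices of all the sets $S_j$ become seeds.

\paragraph{Step 5.}
Let $\calZ$ be the set of configurations that agree with the input on all seeds and give the same outcomes in Steps~1--3. The input belongs to $\calZ$, and $\calZ\subseteq\calB$. Consider any point $u$ and any curve $v$ of $H$, adjacent or not, and any sign. Whether $R(u,v)$ takes this sign somewhere on $\calZ$ is an existential formula whose only free variables are the coordinates of the seeds. Evaluate all these formulas by Lemma~\ref{lem:seedtests}. If only one sign is possible for $(u,v)$, then the pair is {\em resolved}, and we remove it from $E$.

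\begin{lemma}\label{lem:cost}
A round makes $O(N\polylog n)$ tests, each of arity $2^{O(\sqrt{\log n\log\log n})}$. It assigns the correct sign to every pair that it resolves.
\end{lemma}
\begin{proof}
Steps~1--3 make $O(N\polylog n)$ simple tests. There are $O(M_2'+Km^2)$ seeds. In Steps~4 and~5 each formula has $O(k)$ quantified variables, and the number of formulas is $n^{O(m^2)}$. By Lemma~\ref{lem:seedtests} these steps make $k\cdot n^{o(1)}$ tests, which is $O(N)$ by (H1). The signs are correct because the input belongs to $\calZ$.
\end{proof}

It remains to show that many pairs are resolved.

\subsection{Scale Lemma}
\label{sec:scale}

Let $i\in\{1,2\}$. A curve $v$ is {\em $i$-wild} if $a_v$ lies in an $M_i'$-gap that is longer than the distance from $a_v$ to the nearest $M_i$-quantile. The definition for points is the same. For example, if the slopes form a very rapidly increasing sequence, then most curves are wild.

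\begin{lemma}\label{lem:scale}{\em (Scale Lemma)}
At most $N/10$ unsettled edges have a $1$-wild endpoint, and at most $\kappa N$ unsettled edges have a $2$-wild endpoint.
\end{lemma}
\begin{proof}
Write $M=M_i$ and $M'=M_i'$. By~\eqref{equ:par}, it suffices to prove the bound
$$O\big(N\log n\cdot(M^2(M')^{-\gamma}+M^{-\gamma})\big).$$
By symmetry we count only the unsettled edges $(u,v)$ whose curve is wild. We may also assume that the $M$-quantile $a_0$ nearest to $a_v$ satisfies $a_0<a_v$, since negating both $x$ and $a$ gives the other case.

Let $(c,c')$ be the $M'$-gap containing $a_v$. We have $a_0\leq c$ and $c'-c>a_v-a_0$, and therefore $c'-a_0>2(c-a_0)$. Call a gap with these properties {\em wide} for $a_0$. For any $q>0$ and any constant $C_1$, only $O(1)$ wide gaps meet the interval $[a_0+q,\,a_0+C_1q]$.

Define $Y_u$ and $B_v(x_0)$ by~\eqref{equ:YB} for this $a_0$, where $x_0$ ranges over the $M$-quantiles of the $x$-coordinates. Neither $(x_0,c)$ nor $(x_0,c')$ settles the edge. So $R(u,v)+G(x_u,x_0;a_v,c)$ has the sign of $x_u-x_0$, and $R(u,v)+G(x_u,x_0;a_v,c')$ has the opposite sign. Adding $G(x_u,x_0;c,a_0)$ to the first expression, or $G(x_u,x_0;c',a_0)$ to the second, gives $Y_u-B_v(x_0)$. By Observation~\ref{obser:G}(1),
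\begin{equation}\label{equ:ratio}
0\leq c-a_0<\frac{Y_u-B_v(x_0)}{x_u-x_0}<C_0(c'-a_0).
\end{equation}

Let $W_u(r)$ be the number of points $u'$ of $H$ with $|Y_{u'}-Y_u|\leq r$. A radius $r>0$ is {\em critical} for $u$ if $W_u(8r)\geq 2W_u(r/8)$. If $r'\geq 64r$ and $r'$ is critical, then $W_u(8r')\geq 2W_u(8r)$. Hence the critical radii of $u$ are covered by $O(\log n)$ intervals, each with a constant ratio between its endpoints. We say that the edge $(u,v)$ is of {\em type~1} if $|Y_u-B_v(x_0)|$ is critical for $u$ for some $x_0$, and of {\em type~2} otherwise.

\paragraph{Edges of type 1.}
Fix $u$, $a_0$, $x_0$, and one of the intervals of critical radii. Then the ratio in~\eqref{equ:ratio} is determined up to a constant factor, which leaves $O(1)$ choices for the wide gap $(c,c')$. So the type-1 edges at $u$ lead to $O(M^2\log n)$ gaps of order $M'$. Let $u$ select these gaps, and let each curve select its own gap. By Lemma~\ref{lem:spread}, there are $O(M^2(M')^{-\gamma}N\log n)$ edges of type~1.

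\paragraph{Edges of type 2.}
Fix $v$, and with it $a_0$. We claim that the points joined to $v$ by type-2 edges lie in $O(\log n)$ gaps of order $M$. Given the claim, Lemma~\ref{lem:spread} shows that there are $O(M^{-\gamma}N\log n)$ edges of type~2, which finishes the proof.

Choose such points $u$ in $q$ different $M$-gaps. Between any two of them, say $u$ and $u'$, there is an $M$-quantile $x_0$. By~\eqref{equ:ratio}, $B_v(x_0)$ lies strictly between $Y_u$ and $Y_{u'}$. Let $d=|Y_u-Y_{u'}|$. One of the two values, say $Y_u$, is at a distance in $[d/2,d]$ from $B_v(x_0)$. This distance is not critical for $u$, so
\begin{equation}\label{equ:dom}
W_u(4d)<2W_u(d/8).
\end{equation}
When~\eqref{equ:dom} holds, we say that $u$ {\em dominates} $u'$.

Some chosen point $u^*$ is dominated by at least $(q-1)/2$ others. Of these, some $t\geq(q-1)/4$ points $u_1,\ldots,u_t$ have their $Y$-values on the same side of $Y_{u^*}$, at distances $d_1<\cdots<d_t$. The interval of radius $d_j/2$ around $Y_{u^*}$ and the interval of radius $d_j/8$ around $Y_{u_j}$ are disjoint. Both lie within distance $4d_j$ of $Y_{u_j}$, so~\eqref{equ:dom} gives $W_{u^*}(d_j/2)<W_{u_j}(d_j/8)$. Both also lie within distance $2d_j$ of $Y_{u^*}$, and therefore
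\begin{equation}\label{equ:double}
W_{u^*}(2d_j)>2W_{u^*}(d_j/2).
\end{equation}
In particular, every radius in $[d_j,4d_j]$ is critical for $u^*$.

For $j<t$, some value $B_v(x_0)$ lies strictly between $Y_{u_j}$ and $Y_{u_{j+1}}$. Its distance from $Y_{u^*}$ is in $(d_j,d_{j+1})$, and it is not critical for $u^*$ because $(u^*,v)$ is of type~2. Hence $d_{j+1}>4d_j$. Now~\eqref{equ:double} gives $W_{u^*}(d_{j+1}/2)>2W_{u^*}(d_j/2)$. So $t=O(\log n)$, and the claim follows.
\end{proof}

Suppose that we choose a {\em center} $\alpha_u\in I_a$ for each point $u$, and a center $\chi_v\in I_x$ for each curve $v$. An edge $(u,v)$ is {\em central} if $|\hat a_v-\alpha_u|<\theta_v/2$ or $|\hat x_u-\chi_v|<\lambda_u/2$.

\begin{corollary}\label{coro:central}
If at most $\kappa N$ edges are settled, then for every choice of centers at most $3\kappa N$ edges are central.
\end{corollary}
\begin{proof}
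Discard the settled edges and the edges with a $2$-wild endpoint. Together they number at most $2\kappa N$. If a remaining edge has $|\hat a_v-\alpha_u|<\theta_v/2$, then $|a_v-\alpha_u|<\theta_v$. Since $v$ is not $2$-wild, $a_v$ lies in the $M_2$-gap that contains $\alpha_u$. By Lemma~\ref{lem:spread} there are at most $9M_2^{-\gamma}N\leq\kappa N/2$ such edges. The other condition is symmetric.
\end{proof}

\subsection{Pinning Lemma}
\label{sec:pin}

\begin{lemma}\label{lem:pin}{\em (Pinning Lemma)}
Suppose that at most $\kappa N$ edges are settled. For every nonempty set $F$ of edges of $H$, some set of at most $8m^2$ vertices pins all but at most $4\kappa N$ edges of $F$ with respect to $F$.
\end{lemma}
\begin{proof}
We construct a Euclidean norm on the space of infinitesimal displacements. We then show that most edges have bounded functionals in this norm, and that every displacement which fixes a few vertices and nearly preserves the residuals has small norm.

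Give each point $u$ two coordinate functionals $\mu_u,\xi_u$, and each curve $v$ two coordinate functionals $\nu_v,\zeta_v$. Together they are coordinates on $\mathbb{R}^{2k}$. For $\bd\in\mathbb{R}^{2k}$, let $\bd_w$ be its two coordinates at the vertex $w$, and let $|\bd|$ be its standard length. For an edge $g=(u,v)$, define the linear functionals
$$h_{u,a}=\mu_u-f_x(\hat x_u,a)\,\xi_u,\qquad h_{v,x}=\nu_v+f_a(x,\hat a_v)\,\zeta_v,\qquad h_g=h_{u,\hat a_v}-h_{v,\hat x_u}.$$

\paragraph{The norm.}
For a positive definite quadratic form $Q$, write $\|\bd\|=\sqrt{Q(\bd)}$, and write $\|h\|$ for the dual norm of a functional $h$. Put $\tau=m/k$, which is at most $1/2$ by (H1). Define
\begin{gather*}
s_g=\|h_{u,\hat a_v}\|+\|h_{v,\hat x_u}\|+\theta_v\|\xi_u\|+\lambda_u\|\zeta_v\|,\qquad \omega_g=(1+s_g/20)^{-2},\\
Q_w(\bd)=\min\{Q(\bd')\ |\ \bd'_w=\bd_w\}.
\end{gather*}
Fix $\delta>0$. We claim that some positive definite $Q$ satisfies
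\begin{equation}\label{equ:fixed}
Q(\bd)=\delta|\bd|^2+\sum_{g\in F}\omega_g\,h_g(\bd)^2+\tau\sum_wQ_w(\bd)\qquad\text{for all }\bd.
\end{equation}
The right side is a quadratic form that depends continuously on $Q$. It is also monotone in $Q$, because increasing $Q$ decreases all dual norms. So iterating it from $Q=\delta|\bd|^2$ gives an increasing sequence of forms. If $\bd$ is supported on a single vertex, the right side is at most $B(\bd)+Q(\bd)/2$, where $B(\bd)=\delta|\bd|^2+\sum_{g\in F}h_g(\bd)^2$. By induction, $Q(\bd)\leq 2B(\bd)$ for such vectors along the whole sequence. Hence the sequence is bounded, and its limit satisfies~\eqref{equ:fixed}.

From now on, orthogonality refers to this $Q$. Let $U_w$ be the orthogonal complement of $\{\bd\ |\ \bd_w=0\}$, and let $\Pi_w$ be the orthogonal projection onto $U_w$. Then $Q_w(\bd)=\|\Pi_w\bd\|^2$. A functional that depends only on $\bd_w$ is represented by a vector of $U_w$. Equation~\eqref{equ:fixed} implies
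\begin{equation}\label{equ:conseq}
T:=\tau\sum_w\Pi_w\preceq I,\qquad\text{and}\qquad \|h_g\|\leq 1+s_g/20\quad\text{for } g\in F.
\end{equation}

\paragraph{Most edges have bounded functionals.}
Let the center $\alpha_u\in I_a$ minimize $\|h_{u,a}\|$, and let $\chi_v\in I_x$ minimize $\|h_{v,x}\|$. Since $f_{xa}\geq 1$, the difference $h_{u,a}-h_{u,\alpha_u}$ is $\xi_u$ times a number of absolute value at least $|a-\alpha_u|$. The same holds for curves. Therefore, for all $a$ and $x$,
\begin{equation}\label{equ:center}
|a-\alpha_u|\cdot\|\xi_u\|\leq 2\|h_{u,a}\|,\qquad |x-\chi_v|\cdot\|\zeta_v\|\leq 2\|h_{v,x}\|.
\end{equation}
Call an edge $g=(u,v)\in F$ {\em good} if it is not central and $\tr(\Pi_u\Pi_v)\leq 1/4$. By Corollary~\ref{coro:central}, Lemma~\ref{lem:corr}, and~\eqref{equ:conseq}, all but at most $4\kappa N$ edges of $F$ are good.

Let $g$ be good, and put $A=\|h_{u,\hat a_v}\|+\|h_{v,\hat x_u}\|$. Since $g$ is not central,~\eqref{equ:center} gives $s_g\leq 5A$. The cosine of the angle between $h_{u,\hat a_v}$ and $h_{v,\hat x_u}$ is at most $\sqrt{\tr(\Pi_u\Pi_v)}\leq 1/2$, so $A\leq 2\|h_g\|$. By~\eqref{equ:conseq}, $s_g\leq 10+s_g/2$. Thus
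\begin{equation}\label{equ:good}
s_g\leq 20\qquad\text{for every good edge } g.
\end{equation}

\paragraph{Choosing the vertices.}
For a vertex set $S$, let $\Pi$ be the projection onto the orthogonal complement of $\sum_{w\in S}U_w$, and let $T_S=\Pi T\Pi$. Start with $S=\emptyset$, so that $\tr T_S=2m$. Adding a vertex $w$ to $S$ lowers $\tr T_S$ by $\tr(\Pi'_wT_S)$, where $\Pi'_w$ is the projection onto $\Pi U_w$. Since $\Pi'_w\succeq\Pi\,\Pi_w\Pi$, the average decrease over all $w$ is at least $\tr(T_S^2)/(\tau k)$. This exceeds $1/(4m)$ as long as $T_S$ has an eigenvalue greater than $1/2$. So we reach a set $S$ of at most $8m^2$ vertices such that
\begin{equation}\label{equ:half}
\tau\sum_wQ_w(\bd)\leq\|\bd\|^2/2\qquad\text{whenever $\bd_w=0$ for all $w\in S$}.
\end{equation}

\paragraph{Finite displacements.}
Let $z,z'\in\calB$ agree on $S$, and let $e=\max_{g\in F}|R'_g-R_g|$. Define $\bd$ by
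$$\xi_u(\bd)=x'_u-x_u,\qquad h_{u,\alpha_u}(\bd)=\varphi_u(\alpha_u),\qquad \zeta_v(\bd)=a'_v-a_v,\qquad h_{v,\chi_v}(\bd)=\psi_v(\chi_v).$$
Then $\bd$ vanishes on $S$. We have $\varphi_u(a)-\varphi_u(\alpha_u)=-G(x'_u,x_u;a,\alpha_u)$. If we replace the first argument of $f_{xa}$ by $\hat x_u$ in the integral for $G$, we obtain $h_{u,a}(\bd)-h_{u,\alpha_u}(\bd)$. By~\eqref{equ:f} and~\eqref{equ:box}, this replacement changes the integrand by at most $C_0\rho$. Together with~\eqref{equ:center}, and the same argument for curves, this gives
\begin{equation}\label{equ:affine}
|\varphi_u(a)-h_{u,a}(\bd)|\leq 2C_0\rho\,\|h_{u,a}\|\,\|\bd\|,\qquad |\psi_v(x)-h_{v,x}(\bd)|\leq 2C_0\rho\,\|h_{v,x}\|\,\|\bd\|.
\end{equation}
For an edge $g=(u,v)$, expanding the definitions gives the identity
$$R'_g-R_g=\varphi_u(\hat a_v)-\psi_v(\hat x_u)-\big[G(x'_u,\hat x_u;a'_v,\hat a_v)-G(x_u,\hat x_u;a_v,\hat a_v)\big].$$
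On the box~\eqref{equ:box}, the function $G(x,\hat x_u;a,\hat a_v)$ has partial derivatives of absolute value at most $C_0\rho\theta_v$ in $x$ and at most $C_0\rho\lambda_u$ in $a$. So the bracket has absolute value at most $C_0\rho(\theta_v\|\xi_u\|+\lambda_u\|\zeta_v\|)\|\bd\|$. With~\eqref{equ:affine}, every edge $g\in F$, good or not, satisfies
$$|h_g(\bd)|\leq e+2C_0\rho\,s_g\|\bd\|.$$
Since $\sqrt{\omega_g}\leq 1$ and $\sqrt{\omega_g}\,s_g\leq 20$, and since $N\leq n^2$ and $\rho=n^{-3}$,
$$\sum_{g\in F}\omega_gh_g(\bd)^2\leq N\big(e+40C_0\rho\|\bd\|\big)^2\leq 2Ne^2+\|\bd\|^2/4.$$
Substituting this and~\eqref{equ:half} into~\eqref{equ:fixed} yields $\|\bd\|^2\leq 8Ne^2+4\delta|\bd|^2$.

Now let $g=(u,v)$ be good. We have $|\varphi_u(a_v)-\varphi_u(\hat a_v)|\leq C_0\rho\theta_v|\xi_u(\bd)|$. So~\eqref{equ:affine} and~\eqref{equ:good} give
$$|\varphi_u(a_v)|\leq(1+2C_0\rho)\,s_g\|\bd\|\leq 40\|\bd\|\leq 120\,n\,e+80\sqrt{\delta}\,|\bd|.$$
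The same bound holds for $|\psi_v(x_u)|$.

Finally, let $\delta$ tend to zero. The set $S$ and the set of good edges depend on $\delta$ but not on $z,z'$, and there are finitely many possibilities for them. So one possibility occurs for a sequence of values $\delta\to 0$. For fixed $z,z'$, the length $|\bd|$ stays bounded, because the centers lie in compact intervals. In the limit we obtain~\eqref{equ:pin} for all good edges.
\end{proof}

\subsection{Inferring the signs}
\label{sec:infer}

In this subsection $z$ is the input configuration. Let $1\leq j<K$, and let $J$ be an $M_1'$-gap of the slopes. A point $u$ is {\em $(j,J)$-steady} if
$$|\varphi_u(a)|\leq\eta_j/8\qquad\text{for all $a\in J$ and all $z'\in\calZ$}.$$
An edge $(u,v)$ in layer $j+1$ is {\em anchored at $u$} if $a_v$ lies in an $M_1'$-gap $J$ and $u$ is $(j,J)$-steady. Being anchored at $v$ is defined symmetrically, with $\psi_v$ and the gaps of the $x$-coordinates.

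\begin{lemma}\label{lem:anchor}
If at most $\kappa N$ edges are settled, then at least $N/2$ edges are anchored at one of their endpoints.
\end{lemma}
\begin{proof}
Delete from $H$ the settled edges, the edges with a $1$-wild endpoint, and, for each $j$, the edges of $F_j$ that $S_j$ does not pin with respect to $F_j$. By Lemmas~\ref{lem:scale} and~\ref{lem:pin}, we delete at most $\kappa N+N/10+4K\kappa N\leq N/5$ edges. Only the remaining edges are considered below.

For each point $u$ that still has an edge, fix an edge $g_0(u)$ at $u$ in the lowest possible layer. An edge $(u,v)$ is {\em near at $u$} if $a_v$ lies in the same $M_1$-gap as the slope of the curve of $g_0(u)$. It is {\em first at $u$} if no edge $(u,v')$ with $a_{v'}$ in the same $M_1'$-gap as $a_v$ belongs to a lower layer. Make the symmetric definitions at curves. By Lemma~\ref{lem:spread}, at most $18M_1^{-\gamma}N\leq N/10$ edges are near at some endpoint. The edges that are first at a given vertex belong to at most $M_1'$ layers. Applying Lemma~\ref{lem:spread} to the layers, we find that at most $9M_1'K^{-\gamma}N\leq N/10$ edges are first at both endpoints.

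So at least $N/2$ edges have an endpoint at which they are neither near nor first. Let $(u,v)$ be such an edge, and by symmetry let this endpoint be $u$. Let the edge be in layer $j+1$, and let $J$ be the $M_1'$-gap of $a_v$. Since it is not first, there is an edge $(u,v_1)\in F_j$ with $a_{v_1}\in J$. Then $g_0(u)=(u,v_2)$ also belongs to $F_j$, and $a_{v_2}$ lies outside the $M_1$-gap containing $J$. As $v_1$ is not $1$-wild, $|a_{v_1}-a_{v_2}|\geq|J|$, where $|J|$ is the length of $J$.

Let $z'\in\calZ$. It agrees with $z$ on $S_j$, and Step~3 ensures that $|R'_g-R_g|\leq\rho\eta_j$ for all $g\in F_j$. This includes the case $\eta_j=0$. Both edges are pinned, so $|\varphi_u(a_{v_1})|$ and $|\varphi_u(a_{v_2})|$ are at most $W=120n\rho\eta_j$. By Observation~\ref{obser:G}(1), $|x'_u-x_u|\cdot|J|\leq 2W$. By the same observation, every $a\in J$ satisfies
$$|\varphi_u(a)|\leq|\varphi_u(a_{v_1})|+C_0|x'_u-x_u|\cdot|J|\leq(1+2C_0)W\leq\eta_j/8.$$
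Thus $u$ is $(j,J)$-steady.
\end{proof}

The edges of $H$ were tested directly, so resolving them is no gain by itself. The next lemma places many of them in a range of resolved pairs, which allows us to pass from the sample to $E$.

\begin{lemma}\label{lem:progress}
There is a $k$-range that contains at least $N/\polylog n$ edges of $H$ and consists entirely of pairs resolved in Step~5.
\end{lemma}
\begin{proof}
For each choice of $(x_0,a_0)$ in Step~2, the pairs of vertices of $H$ satisfying~\eqref{equ:settle} form a $k$-range. The label of a vertex consists of its coordinates together with $x_0$ and $a_0$. All these pairs are resolved. There are $\polylog n$ choices, so we are done if more than $\kappa N$ edges are settled.

Otherwise, Lemma~\ref{lem:anchor} applies. By symmetry, assume that at least $N/4$ edges are anchored at their points. Among them, at least $N/(12KM_1')$ share the same layer $j+1$, the same gap $J$, and the same sign $\sigma\in\{-1,0,1\}$ of the residual. Let $F^*$ be the set of these edges, and let $U$ be the set of $(j,J)$-steady points.

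For each curve $v$ that has an edge in $F^*$, let $(u_v,v)$ be such an edge with the smallest value of $|R|$. Let $a_v^-$ and $a_v^+$ be the infimum and the supremum of $a'_v$ over $z'\in\calZ$. Note that $a'_v\in J$ for all $z'\in\calZ$. For $u\in U$, define in terms of the input coordinates
$$D_{uv}(a)=\big(y_u-f(x_u,a)\big)-\big(y_{u_v}-f(x_{u_v},a)\big).$$
Both $u$ and $u_v$ are steady. Hence, for all $z'\in\calZ$,
\begin{equation}\label{equ:D}
\big|R'(u,v)-R'(u_v,v)-D_{uv}(a'_v)\big|\leq\eta_j/4.
\end{equation}
Let $T$ be the set of these pairs $(u,v)$ for which, at both $a=a_v^-$ and $a=a_v^+$,
$$\sigma D_{uv}(a)\geq-\eta_j/4\quad\text{if }\sigma\neq 0,\qquad\qquad D_{uv}(a)=0\quad\text{if }\sigma=0.$$
This is a $k$-range. The label of $u$ consists of its coordinates, and the label of $v$ consists of $a_v^-$, $a_v^+$, $\eta_j$, and the coordinates of $u_v$. Since $D_{uv}$ is monotone by Observation~\ref{obser:G}(2), the condition holds at $a_v^-$ and $a_v^+$ if and only if it holds at $a'_v$ for all $z'\in\calZ$.

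Suppose that $\sigma\neq 0$. If $(u,v)\in F^*$, then the sorting in Step~3 ensures that $\sigma R'(u,v)\geq\sigma R'(u_v,v)$ on all of $\calZ$. By~\eqref{equ:D}, $(u,v)\in T$. Next, let $(u,v)$ be any pair of $T$. On all of $\calZ$, the number $\sigma R'(u_v,v)$ is positive and at least $\eta_j$. By~\eqref{equ:D},
$$\sigma R'(u,v)\geq\sigma R'(u_v,v)-\eta_j/2>0.$$
So the pair is resolved.

If $\sigma=0$, then layer $j+1$ contains a zero residual, and so $\eta_j=0$. Now~\eqref{equ:D} says that $R'(u,v)=D_{uv}(a'_v)$ on $\calZ$. Again $F^*\subseteq T$, and all pairs of $T$ are resolved.
\end{proof}

\subsection{Wrapping things up}
\label{sec:summary}

\paragraph{Proof of Theorem~\ref{theo:sign}.}
Initially $E$ contains all point-curve pairs. While $|E|\geq n^{1+2\eps}$, we perform a round. At the end, we test the remaining pairs one by one.

Consider a round whose graph has $N$ edges, and let $T$ be the range given by Lemma~\ref{lem:progress}. Then $|T\cap E'|\geq N/\polylog n$. By (H1), this is much larger than $k\log n$. So Lemma~\ref{lem:sample} gives
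$$|T\cap E|\geq\frac{N}{p\cdot\polylog n}=|E|\cdot\frac{N}{n^{1+2\eps}\polylog n}.$$
All these pairs leave $E$. Since $|E|\leq n^2$ at the start, the fractions of $E$ removed in all rounds add up to $O(\log n)$. Therefore the values of $N$ add up to $O(n^{1+2\eps}\polylog n)$. Lemma~\ref{lem:cost} now gives the depth and the arity. \hfill$\Box$

\bigskip
Combining Theorem~\ref{theo:sign} with Lemma~\ref{lem:reduce}, and rescaling $\eps$, we obtain our main result.

\begin{theorem}\label{theo:main}
For every fixed $\eps>0$, there is an algebraic decision tree of depth $O(n^{1+\eps})$ and arity $2^{O(\sqrt{\log n\log\log n})}$ for each of the following problems.
\begin{enumerate}
\item Given $n$ points and $n$ disks of a common radius $r$, decide for each point and each disk whether the point is inside, on the boundary of, or outside the disk. Here $r^2$ may be a constant or a polynomial of constant degree in $O(1)$ input coordinates.
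\item Given $n$ points and $n$ lines, decide for each point and each line whether the point is on the line and, if not, on which side it lies.
\end{enumerate}
\end{theorem}

\paragraph{Remark.}
Letting $\eps$ tend to zero slowly enough gives depth $n^{1+o(1)}$ with arity $n^{o(1)}$. The only tests that are not simple are those of Steps~4 and~5, and they involve only the seeds.

\section{Applications}
\label{sec:app}

A leaf of the tree of Theorem~\ref{theo:main} knows all point-curve positions. Any function of these positions can therefore be stored at the leaf.

\subsection{Batched range counting and intersection counting}

\begin{theorem}
For every fixed $\eps>0$, the following problems of size $n$ have local algebraic decision trees of depth $O(n^{1+\eps})$:
\begin{enumerate}
\item batched range counting for unit disks or for halfplanes;
\item finding all incidences between points and lines, or between points and unit circles, and in particular Hopcroft's problem and unit-distance detection;
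\item finding all intersecting pairs among congruent circles, or among line segments.
\end{enumerate}
Every decision tree for the problems of the first item has depth $\Omega(n\log n)$.
\end{theorem}
\begin{proof}
The first two items are immediate from Theorem~\ref{theo:main}. Two circles of radius $r$ meet if and only if their centers are within distance $2r$. Whether two segments meet is determined by the positions of their endpoints relative to their supporting lines, together with the lexicographic order of the endpoints. The coefficients of a supporting line are rational functions of four input coordinates, so clearing denominators keeps the tests local.

For the lower bound, place the points on a short segment. For each $j$, some unit disk and some halfplane contain exactly the first $j$ points. So every permutation of $1,\ldots,n$ occurs as the list of counts.
\end{proof}

\subsection{The distance selection problem}

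For a set $P$ of $n$ points, let $G_r(P)$ be the graph that joins two points when their distance is at most $r$. Consider a property of graphs on $P$ that holds for the complete graph and is preserved when edges are added. Its {\em threshold} is the least $r\geq 0$ for which $G_r(P)$ has the property. The threshold is the distance between two points of $P$, possibly equal ones.

\begin{lemma}\label{lem:threshold}
For every such property and every fixed $\eps>0$, a local algebraic decision tree of depth $O(n^{1+\eps})$ finds a pair of points whose distance is the threshold $r^*$, together with the graph $G_{r^*}(P)$.
\end{lemma}
\begin{proof}
We maintain a set $X$ of candidate pairs, initially all pairs of points. Over all inputs, the pairwise distances can be ordered in $n^{O(n)}$ ways, by (a) of Section~\ref{sec:basic}. Hence there is a sample of $O(n\log n)$ pairs from $X$ with the following property. For every input and every $r$, the fraction of pairs with distance at most $r$ is the same in the sample as in $X$, up to an error of $1/8$, and so is the fraction with distance at least $r$. Indeed, a random sample drawn with replacement has this property by the Chernoff and union bounds.

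Sort the sample by distance, and let $r$ be its median. Apply Theorem~\ref{theo:main} to $P$ and the disks of radius $r$ centered at the points of $P$. This compares every distance with $r$ and determines $G_r(P)$. If the property holds, record $r$ and $G_r(P)$, and remove the candidates with distance at least $r$. Otherwise, remove those with distance at most $r$. At least $3/8$ of the candidates are removed, so $X$ is empty after $O(\log n)$ iterations. A pair at distance $r^*$ is removed only when $r=r^*$, so the last recorded value is $r^*$. The logarithmic factor is absorbed by rescaling $\eps$.
\end{proof}

Applying Lemma~\ref{lem:threshold} to the property of having at least $j$ edges gives the following.

\begin{theorem}
For every fixed $\eps>0$ and every $j$, the $j$-th smallest distance among $n$ points in the plane can be found by a local algebraic decision tree of depth $O(n^{1+\eps})$.
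\end{theorem}

\subsection{The discrete $2$-center problem}

Two disks of radius $r$ centered at points of $P$ cover $P$ if and only if their centers form a dominating set of $G_r(P)$. Having a dominating set of size at most two is preserved when edges are added. So Lemma~\ref{lem:threshold} finds the optimal radius $r^*$, and the centers can be read off $G_{r^*}(P)$.

\begin{theorem}
For every fixed $\eps>0$, the discrete $2$-center problem for $n$ points in the plane has a local algebraic decision tree of depth $O(n^{1+\eps})$.
\end{theorem}

\paragraph{Remark.}
The same argument applies to the discrete center problem with any number of centers, and to bottleneck matching.

\section{Concluding remarks}
\label{sec:con}

We have shown that the exponent $4/3$ of offline range searching in the plane is not forced by the number of tests, even when each test sees only $n^{o(1)}$ coordinates. Consequently, a lower bound of the form $n^{1+\Omega(1)}$ for algebraic decision trees cannot follow from a restriction to arity $n^{o(1)}$ alone. It would have to use a bound on the degree, or a much smaller arity.

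The main remaining question is whether the high-degree tests can be avoided. We need them because a residual, viewed as a function of the seeds, is defined by a large system of equations, and we have no good bound on its algebraic degree. It would also be interesting to reduce the arity to a constant, as is possible for 3SUM~\cite{ref:KLM}. Finally, our argument is planar: the Scale Lemma relies on the linear order of the slopes. An analogue in higher dimensions might give near-linear trees for offline halfspace range searching in every fixed dimension.

\footnotesize
\appendix

\normalsize
\section*{APPENDIX}

\section{Proof of Lemma~\ref{lem:corr}}

We follow the ideas of~\cite{ref:BRS,ref:ABS}. Many correlated edges force many large eigenvalues, and many large eigenvalues force a small dense subgraph, which (H2) excludes. Put
$$\beta=\kappa/48,\qquad t=\Big\lceil\sqrt{\log n/\log\log n}\,\Big\rceil,\qquad q=k^{-1/(2t)}.$$
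Since $1/\beta=\polylog n$ and $k\leq 3n$, a sufficiently large constant $C'$ in the definition of $m$ ensures that
\begin{equation}\label{equ:m}
m>32\,q^{-2}\,(12/q)^{2/\eps}\,\beta^{-2t-1}.
\end{equation}
Suppose that more than $\kappa N$ edges satisfy $\tr(\Pi_u\Pi_v)>1/4$. Let $A$ be the adjacency matrix of these edges, divided by $\Delta$. It is symmetric and nonnegative, and its row sums are at most $1$.

\paragraph{Many large eigenvalues.}
Define the $k\times k$ matrix $\Gamma$ by $\Gamma_{ww'}=\tr(\Pi_w\Pi_{w'})$. It is a Gram matrix, so it is positive semidefinite, and its trace is $2k$. Its entries are nonnegative and its row sums are at most $2k/m$, so its operator norm is at most $2k/m$. By (H1),
$$\tr(A\Gamma)\geq\frac{\kappa N}{2\Delta}\geq\frac{\kappa k}{12}=4\beta k.$$
Let $r$ be the number of eigenvalues of $A$ that exceed $\beta$. Computing the trace in an eigenbasis of $A$ gives $\tr(A\Gamma)\leq 2\beta k+2rk/m$. Hence $r\geq\beta m$.

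\paragraph{A small set with large norm.}
We have $\tr(A^{2t})\geq m\beta^{2t+1}$. Put $s=k/(m\beta^{2t+1})$, which is at most $k$ by~\eqref{equ:m}. Some standard basis vector $z_0$ satisfies $\|A^tz_0\|_2^2\geq 1/s$. The vectors $z_j=A^jz_0$, $0\leq j\leq t$, are nonnegative and satisfy $\|z_j\|_1\leq 1$ and $\|z_j\|_2^2\geq 1/s$. Since $\|z_0\|_2=1$ and $\|z_t\|_2\geq k^{-1/2}$, some $j<t$ has $\|z_{j+1}\|_2\geq q\|z_j\|_2$. For this $j$,
$$z_{j+1}^{\top}Az_j=\|z_{j+1}\|_2^2\geq q\,\|z_j\|_2\,\|z_{j+1}\|_2.$$
Let $S$ be the set of vertices at which $z_j$ or $z_{j+1}$ is at least $q^2/(16s)$. Then $|S|\leq 32s/q^2$. For each of the two vectors, the part outside $S$ has squared length at most $q^2/(16s)$, so its length is at most $q/4$ times that of the whole vector. Restricting both vectors to $S$ shows that the principal submatrix $A_S$ has operator norm at least $q/2$.

\paragraph{The contradiction.}
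Let $d=9\Delta(|S|/k)^{\eps}$. By (H1) and (H2), every subset $S'\subseteq S$ spans at most $d|S'|/2$ edges. By repeatedly removing a vertex of minimum degree, we can orient the edges spanned by $S$ so that all out-degrees are at most $d$. The adjacency matrix of this orientation has row sums at most $d$ and column sums at most $\Delta$, so its operator norm is at most $\sqrt{d\Delta}$. Therefore
$$\frac q2\leq\|A_S\|\leq\frac{2\sqrt{d\Delta}}{\Delta}=6\left(\frac{|S|}{k}\right)^{\eps/2}\leq 6\left(\frac{32}{q^2\,m\,\beta^{2t+1}}\right)^{\eps/2}.$$
This contradicts~\eqref{equ:m}, and Lemma~\ref{lem:corr} follows.

\end{document}
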